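\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\car}{\curvearrowright}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Unique prime factorization for equivalence relations]
{Unique prime factorization for non-inner amenable equivalence relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

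\begin{abstract}
We prove that any two direct product decompositions of an ergodic, probability measure preserving, non-inner amenable equivalence relation have a common refinement. Thus prime factorization is unique for every such relation, and in particular for the orbit equivalence relation of any free ergodic action of any non-inner amenable group. No geometric, algebraic or cohomological assumption is made on the prime factors, and strong ergodicity is not needed. We also determine all product decompositions of the orbit equivalence relation of a free ergodic action of an arbitrary icc group with property (T). Each one comes from a product decomposition of a finite index subgroup and of its action.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
A free probability measure preserving (pmp) action $\Gamma\car X$ of a countable group gives rise to the orbit equivalence relation $\cR(\Gamma\car X)$, which carries the same information as the inclusion $L^\infty(X)\subset L^\infty(X)\rtimes\Gamma$ \cite{FM77}. An ergodic countable pmp equivalence relation with infinite classes is said to be of \emph{type II$_1$}. It is \emph{prime} if it is not the direct product of two relations of type II$_1$. There are two basic problems: to decide which relations are prime, and to decide whether a product of prime relations determines its factors.

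Zimmer proved primeness for actions of lattices in simple Lie groups \cite{Zi83}, and Adams for actions of hyperbolic groups \cite{Ad94}. Uniqueness theorems began with the work of Monod and Shalom on measure equivalence \cite{MS06} and that of Ozawa and Popa on II$_1$ factors \cite{OP04}. Hoff obtained one for strongly ergodic relations with suitable non-trivial $1$-cohomology \cite{Ho16}. Drimbe classified the tensor decompositions of $L^\infty(X)\rtimes\Gamma$ for all free ergodic actions of products of icc hyperbolic groups with property (T). He also proved unique factorization for products of arbitrary free ergodic actions of icc hyperbolic groups, free products and certain wreath products \cite{Dr19a}. For equivalence relations, Drimbe and Houdayer obtained the corresponding results for Zariski dense discrete subgroups of simple algebraic groups \cite{DH24}.

Each of these uniqueness theorems rests on a special feature of the primes: bounded cohomology, a boundary, a deformation, or an ambient algebraic group. Less is known in general. Marrakchi showed that a product of two ergodic relations absorbs the hyperfinite one only if one of the factors does \cite{Ma18}. Spaas showed that a non-Schmidt relation is determined, up to stable isomorphism, by its product with the hyperfinite one \cite{Sp21}. Isono and Marrakchi showed that a separable full factor has only countably many tensor decompositions up to stable unitary conjugacy \cite{IM19}. These results do not say how two arbitrary decompositions are related.

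For groups, on the other hand, uniqueness is a general law. Any two direct decompositions of a group with trivial center have a common refinement (see \cite{Ku56}, and \cite{CJT64} for the abstract \emph{strict refinement property}). The goal of this paper is to establish this law in orbit equivalence.

\subsection{Statement of the main results}
The role of a trivial center is played by \emph{non-inner amenability}, in the sense of Kida and Tucker-Drob \cite{KT20} (see Section \ref{S:ia}). By \cite{KT20}, the relation $\cR(\Gamma\car X)$ of a free ergodic pmp action is not inner amenable in each of the following cases.
\begin{enumerate}
\item $\Gamma$ is not inner amenable and the action is arbitrary. This covers icc groups with property (T), icc acylindrically hyperbolic groups \cite{DGO17}, groups with positive first $\ell^2$-Betti number \cite{CSU16}, linear groups with trivial amenable radical \cite{TD20}, and Thompson's groups $T$ and $V$ \cite{HO17}.
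\item $\Gamma$ is any non-amenable group and the action is the diagonal product of a Bernoulli action with an arbitrary ergodic action.
\end{enumerate}

We regard a stable isomorphism as a map defined on the whole space. We write $f\sim g$ if $f(x)$ and $g(x)$ are equivalent for almost every $x$ (see Section \ref{S:term}).

\begin{main}\label{A}
Let $\cR_1,\dots,\cR_m$ and $\cS_1,\dots,\cS_n$ be ergodic pmp equivalence relations, and assume that no $\cR_i$ is inner amenable. Let
$$\theta:\cS_1\times\dots\times\cS_n\to\cR_1\times\dots\times\cR_m$$
be a stable isomorphism.

Then there exist ergodic pmp equivalence relations $\cE_{ij}$, possibly trivial, and stable isomorphisms
$$\alpha_i:\cE_{i1}\times\dots\times\cE_{in}\to\cR_i,\qquad \beta_j:\cE_{1j}\times\dots\times\cE_{mj}\to\cS_j$$
such that $\theta\circ(\beta_1\times\dots\times\beta_n)\sim\alpha_1\times\dots\times\alpha_m$ as maps on $\prod_{i,j}\cE_{ij}$.
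\end{main}

In other words, every isomorphism between such products is a regrouping of factors. In the next statement $\cR^t$ denotes an amplification, $\mathcal F(\cR)$ is the fundamental group, and $\cR_I=\prod_{i\in I}\cR_i$.

\begin{mcor}\label{B}
Let $\cR_1,\dots,\cR_m$ be prime, non-inner amenable equivalence relations of type II$_1$, and put $\cR=\cR_1\times\dots\times\cR_m$.
\begin{enumerate}
\item Let $\theta:\cS_1\times\dots\times\cS_n\to\cR$ be an isomorphism, with every $\cS_j$ of type II$_1$. Then there are a partition $I_1\sqcup\dots\sqcup I_n=\{1,\dots,m\}$ into non-empty sets and stable isomorphisms $\theta_j:\cS_j\to\cR_{I_j}$ with $\theta\sim\theta_1\times\dots\times\theta_n$. In particular, $\cS_j\cong\cR_{I_j}^{t_j}$ for some $t_j>0$ with $t_1\cdots t_n=1$.
\item If in \emph{(1)} every $\cS_j$ is prime, then $n=m$ and, after reordering, $\cS_j\cong\cR_j^{t_j}$ for all $j$.
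\item $\mathcal F(\cR)=\mathcal F(\cR_1)\cdots\mathcal F(\cR_m)$.
\end{enumerate}
\end{mcor}

Corollary \ref{B} contains the unique factorization results \cite[Corollaries B and C]{DH24}, and removes strong ergodicity from the second of them. Its main point is that the reason why the $\cR_i$ are prime is irrelevant.

Our second theorem solves the primeness problem for all icc groups with property (T). Recall that $\Gamma\car X$ is \emph{induced} from $\Gamma_0\car X_0$ if $X_0\subset X$ is $\Gamma_0$-invariant and the sets $\gamma X_0$, $\gamma\Gamma_0\in\Gamma/\Gamma_0$, partition $X$.

\begin{main}\label{C}
Let $\Gamma$ be a countable group with property (T) and let $\Gamma\car X$ be a free ergodic pmp action. Let $\theta:\cS_1\times\cS_2\to\cR(\Gamma\car X)$ be a stable isomorphism, with $\cS_1,\cS_2$ of type II$_1$.

Then there exist commuting infinite subgroups $\Sigma_1,\Sigma_2<\Gamma$ such that $\Gamma_0=\Sigma_1\Sigma_2$ has finite index and $\Gamma\car X$ is induced from an action $\Gamma_0\car X_0$.

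Moreover, if $\Gamma$ is icc, then $\Gamma_0=\Sigma_1\times\Sigma_2$, the action $\Gamma_0\car X_0$ is a product action $\Sigma_1\times\Sigma_2\car X_1\times X_2$, and $\theta\sim\theta_1\times\theta_2$ for some stable isomorphisms $\theta_i:\cS_i\to\cR(\Sigma_i\car X_i)$.
\end{main}

Say that a group is \emph{virtually a product} if some finite index subgroup is a direct product of two infinite groups. By Theorem \ref{C}, if an icc group with property (T) is not virtually a product, then all its free ergodic actions have prime orbit equivalence relations. Examples are $\mathrm{SL}_3(\mathbb Z[\sqrt2])$, $\mathbb Z^3\rtimes\mathrm{SL}_3(\mathbb Z)$, and all infinite simple groups with property (T).

Property (T) is invariant under stable orbit equivalence \cite[Corollary 1.4]{Fu99a}. Hence Theorem \ref{C}, applied inductively, also removes the bi-exactness and weak amenability assumptions from Drimbe's rigidity theorem for product actions \cite{Dr19b}.

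\begin{mcor}\label{D}
Let $\Gamma=\Gamma_1\times\dots\times\Gamma_n$, where each $\Gamma_i$ is an icc group with property (T) which is not virtually a product. Let $\Gamma\car X$ be a free ergodic pmp action.

Then there is exactly one partition $S_1\sqcup\dots\sqcup S_k=\{1,\dots,n\}$ for which $\Gamma\car X$ is a product of actions $\Gamma_{S_j}\car X_j$ with prime orbit equivalence relations. Every product decomposition of $\cR(\Gamma\car X)$ is obtained by grouping these $k$ relations, as in Corollary \ref{B}. In particular, $\cR(\Gamma\car X)$ is prime if every $\Gamma_i$ acts ergodically.
\end{mcor}

This was known for products of weakly amenable bi-exact groups \cite{Dr19a}, and for products of Zariski dense discrete subgroups of simple algebraic groups \cite{DH24}.

\begin{remark}
Theorem \ref{A} needs some hypothesis. Let $\cR_0$ be the tail relation on $(\mathbb Z/2\mathbb Z)^{\mathbb N}$, and consider the automorphism $\theta(a,b)=(a+b,b)$ of $\cR_0\times\cR_0$. Combine the first coordinate of $\theta(a,b)$ with the second coordinate of $\theta(a,b')$, and apply $\theta^{-1}$. If $\theta$ were a regrouping, the first coordinate of the result would almost always be equivalent to $a$. But it equals $a+b+b'$.

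We do not know whether products of inner amenable primes always determine their factors up to stable isomorphism. We also stress that our results concern equivalence relations. Unlike \cite{Dr19a}, they do not address tensor decompositions of the associated II$_1$ factor which do not respect the Cartan subalgebra.
\end{remark}

{\bf Comments on the proof of Theorem \ref{A}.}
For groups the argument is short. If $B\times B'=A_1\times A_2$ and $(a_1,a_2)\in B$, then $(a_1,e)$ commutes with $B'$. So it lies in $B$ when $B'$ has trivial center.

Now suppose that $\cS\times\cT=\cR_1\times\cR_2$ on $Y\times Z=X_1\times X_2$. Given equivalent points $(x_1,x_2)$ and $(x_1',x_2')$ of a fiber $Y\times\{z\}$, we would like the \emph{corner} $(x_1',x_2)$ to lie in the same fiber. An element of the full group of $\cT$ is piecewise a product map of $X_1\times X_2$, but the pieces are unions of rectangles only up to a set of small measure. The corners could all fall in this exceptional set. This is the main difficulty.

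We get around it by never applying $\cT$ at the corner. Instead, we compare two random configurations having the same corner, and deduce from non-inner amenability that the corner determines $z$ with high probability. Before forming the corner we resample $x_2$ conditionally on $(x_1,z)$. A mass transport argument then bounds the density of at least half of the distribution of the corner. These two facts survive as the two points become independent. They force the measure on the saturation of the fiber to be equivalent to a product measure. So fibers produce decompositions of $\cS$, and a countability argument shows that one decomposition works for almost all fibers.

\section{Preliminaries}

\subsection{Terminology}\label{S:term}
All spaces are standard Borel, and all equivalence relations are Borel with countable classes. They are pmp unless stated otherwise. We write $x\sim x'$ for equivalent points, $\Delta$ for the diagonal, and $\|\cdot\|$ for the total variation norm of a measure. For a partition $\cP$, we denote by $\cP(x)$ the atom containing $x$. For a product group we put $\Gamma_S=\prod_{i\in S}\Gamma_i$.

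Every relation $\cR$ is the orbit relation of a countable group of Borel automorphisms \cite{FM77}. A $\sigma$-finite measure $\mu$ is invariant exactly when the \emph{mass transport} identity
$$\int\sum_{x'\sim x}\phi(x,x')\,d\mu(x)=\int\sum_{x\sim x'}\phi(x,x')\,d\mu(x')$$
holds for all Borel $\phi\ge0$. Either side defines a measure $m_\cR$ on $\cR$. The full group $[\cR]$ of a pmp relation is separable for the metric $\mu\{x:gx\ne hx\}$. If $\cR$ is ergodic, then it is either finite or of type II$_1$, and $[\cR]$ contains an ergodic transformation (see \cite[Theorem 3.5]{Ke10}).

Let $\cS$ and $\cR$ be ergodic relations on $(Y,\mu_Y)$ and $(X,\mu_X)$. A Borel map $f:Y\to X$ is a \emph{homomorphism} if $y\sim y'$ implies $f(y)\sim f(y')$ on a conull set. It is a \emph{stable isomorphism} if the converse implication also holds on a conull set and $f_*\mu_Y\ll\mu_X$.

We use the following standard facts (see \cite{Fu99b}). A stable isomorphism $f$ restricts to an isomorphism $\cS|_A\cong\cR|_{f(A)}$ for some non-null $A$. Its \emph{index} $t=\mu_X(f(A))/\mu_Y(A)$ depends only on $f$ up to $\sim$, and $\cS\cong\cR^t$. The index is multiplicative under compositions and products. Stable isomorphisms are invertible up to $\sim$, and those of index $1$ are equivalent to isomorphisms. The group $\mathcal F(\cR)$ consists of the indices of the stable isomorphisms $\cR\to\cR$.

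By Fubini's theorem, if a product map $f_1\times f_2$ is equivalent to a stable isomorphism, then $f_1$ and $f_2$ are stable isomorphisms. The definition also makes sense for ergodic $\sigma$-finite invariant measures. Such a relation is stably isomorphic to its restriction to any set of finite positive measure.

Finally, let $Y=W_1\times W_2$ carry a product measure, with coordinate maps $w_1,w_2$. We say that $f:Y\to X$ \emph{depends only on $w_1$} if $f(a,b)\sim f(a,b')$ for almost every $(a,b,b')$. Equivalently, $f\sim f_1\circ w_1$ for some Borel map $f_1$.

\subsection{Inner amenability}\label{S:ia}
Let $\cT$ be an ergodic relation on $(Z,\nu)$. Call a state $\varphi$ on $L^\infty(\cT,m_\cT)$ a \emph{central mean} if it is invariant under $h\times h$ for all $h\in[\cT]$, and if
$$\varphi\big(\cT\cap(A\times A^c)\big)=0\quad\text{for every Borel set }A\subset Z.$$
Both marginals of a central mean equal $\nu$. Indeed, they are $[\cT]$-invariant means on $Z$, and sets of equal measure are conjugate under $[\cT]$.

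The relation $\cT$ is \emph{inner amenable} if it has a central mean with $\varphi(\Delta)=0$. This agrees with the definition of \cite{KT20}, by Theorem 3.6 and Lemma 3.14 there. The property is invariant under stable isomorphism \cite[Section 3]{KT20}. If $\cT$ is not inner amenable, then every central mean has $\varphi(\Delta)=1$. Otherwise we could restrict it to $\cT\setminus\Delta$ and normalize.

\begin{lemma}\label{L:product}
A product $\cS\times\cT$ of ergodic relations is inner amenable if and only if $\cS$ or $\cT$ is.
\end{lemma}

\begin{proof}
A central mean on $\cS\times\cT$ projects to central means on $\cS$ and on $\cT$. If both projections are carried by the diagonal, then so is the mean.

Conversely, let $\cS$ act on $(Y,\mu_Y)$, and let $\varphi$ be a central mean on $\cT$ with $\varphi(\Delta)=0$. Put
$$\tilde\varphi(\phi)=\varphi\Big((z,z')\mapsto\int_Y\phi\big((y,z),(y,z')\big)\,d\mu_Y(y)\Big).$$
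Then $\tilde\varphi(\Delta)=0$, and both marginals of $\tilde\varphi$ equal $\mu_Y\times\nu$. It vanishes on $A\times A^c$ when $A$ is a finite union of rectangles, and hence for all $A$ by approximation. It is invariant under $[\cS]\times[\cT]$. Every element of $[\cS\times\cT]$ lies piecewise in this subgroup, so $\tilde\varphi$ is a central mean (see \cite[Remark 3.9]{KT20}).
\end{proof}

\begin{lemma}\label{L:gap}
Let $\cT$ be ergodic and not inner amenable. Then there exist a finite symmetric set $F\subset[\cT]$, a finite Borel partition $\cP$ of $Z$, and $\delta>0$ with the following property. If $\lambda$ is a probability measure on $\cT$ with marginals $\nu$ such that
$$\max_{h\in F}\|(h\times h)_*\lambda-\lambda\|\le\delta\quad\text{and}\quad\lambda\{(z,z'):\cP(z)\ne\cP(z')\}\le\delta,$$
then $\lambda(\Delta)\ge3/4$.
\end{lemma}

\begin{proof}
Otherwise, choose a counterexample $\lambda$ for each triple $(F,\cP,\delta)$. Since its marginals are $\nu$, it is absolutely continuous with respect to $m_\cT$. So it defines a state on $L^\infty(\cT,m_\cT)$. A weak$^*$ cluster point of the resulting net is a central mean with $\varphi(\Delta)\le3/4$, a contradiction.
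\end{proof}

\subsection{Relatively independent joinings}
Let $\rho$ be a finite measure on $\Omega$, and let $f:\Omega\to W$ be Borel. Disintegrate $\rho=\int\rho_w\,d(f_*\rho)(w)$ and put
$$\rho\otimes_f\rho=\int\rho_w\times\rho_w\,d(f_*\rho)(w).$$
This measure depends only on $\rho$ and on the $\sigma$-algebra generated by $f$.

\begin{lemma}\label{L:joining}
Let $\rho$ be a probability measure, and let $T$ be a Borel automorphism of $\Omega$ with $\|T_*\rho-\rho\|\le\varepsilon$. Suppose that there are Borel maps $a,b:W\to W$ such that
$$f\circ T=a\circ f\quad\text{and}\quad f=b\circ f\circ T$$
on a Borel set $G$ with $\rho(G)\ge1-\varepsilon$. Then
$$\|(T\times T)_*(\rho\otimes_f\rho)-\rho\otimes_f\rho\|\le9\varepsilon.$$
\end{lemma}

\begin{proof}
Let $r,s$ be finite positive measures, with normalizations $\bar r,\bar s$. From
$$r\times\bar r-s\times\bar s=(r-s)\times\bar r+s\times(\bar r-\bar s)$$
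we get $\|r\times\bar r-s\times\bar s\|\le3\|r-s\|$. Disintegrating two finite measures $\sigma,\sigma'$ over $f_*(\sigma+\sigma')$ and applying this to the fibers gives
\begin{equation}\label{lip}
\|\sigma\otimes_f\sigma-\sigma'\otimes_f\sigma'\|\le3\|\sigma-\sigma'\|.
\end{equation}

Now let $\sigma=\rho|_G$. On $G$, the maps $f$ and $f\circ T$ generate the same $\sigma$-algebra. Hence $(T\times T)_*(\sigma\otimes_f\sigma)=T_*\sigma\otimes_fT_*\sigma$. Since $\|\sigma-\rho\|\le\varepsilon$ and $\|T_*\sigma-\rho\|\le2\varepsilon$, the lemma follows from \eqref{lip}.
\end{proof}

\subsection{Property (T) and large subrelations}
The following lemma is needed only for Theorem \ref{C}. Its proof is a well known use of the positive definite function of a subrelation; compare \cite{IKT09}.

\begin{lemma}\label{L:T}
Let $\Gamma$ have property (T), and suppose that $\cR(\Gamma\car X)=\cS\times\cT$ on $(X,\mu)=(Y,\mu_Y)\times(Z,\nu)$. Then there exist a finite set $F\subset[\cT]$ and $\delta>0$ with the following property. If $\mathcal A\subset\cT$ is a subrelation and
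$$\nu\{z:(hz,z)\in\mathcal A\text{ for all }h\in F\}\ge1-\delta,$$
then $\mathcal A|_V=\cT|_V$ for some non-null set $V\subset Z$.
\end{lemma}

\begin{proof}
Choose a finite set $K\subset\Gamma$ and $\delta>0$ such that, in any unitary representation, a unit vector $\xi$ with $\max_{\gamma\in K}\|\gamma\xi-\xi\|^2\le4\delta$ is at distance less than $1/2$ from an invariant vector. Choose $F$ so that, for each $\gamma\in K$, the $Z$-coordinate of $\gamma(y,z)$ lies in $Fz$ outside a set of measure $\delta$.

Given $\mathcal A$, put $\mathcal B=\cS\times\mathcal A$. Let $\Gamma$ act on $\int_X^\oplus\ell^2(\Gamma x/\mathcal B)\,d\mu(x)$ by $(\gamma\eta)(x)=\eta(\gamma^{-1}x)$. Let $\xi(x)$ be the basis vector of the $\mathcal B$-class of $x$. For $\gamma\in K$ we have
$$\|\gamma\xi-\xi\|^2=2\mu\{x:(\gamma x,x)\notin\mathcal B\}\le4\delta.$$
So there is a vector $\eta$, constant on orbits, for which $B=\{x:\|\xi(x)-\eta(x)\|<1/2\}$ is non-null. If $x,x'\in B$ lie in the same orbit, then $\|\xi(x)-\xi(x')\|<1$, and so $(x,x')\in\mathcal B$. Let $V$ be a non-null section $\{z:(y,z)\in B\}$.
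\end{proof}

\section{From decompositions of a product to decompositions of a factor}

This section contains the two ingredients of Theorem \ref{A}. For the first, we fix ergodic relations $\cS,\cT,\cR_1,\cR_2$ on $(Y,\mu_Y)$, $(Z,\nu)$, $X_1$, $X_2$, and an isomorphism
$$\pi=(\pi_1,\pi_2):\cS\times\cT\to\cR_1\times\cR_2.$$
We use $\pi$ to identify an invariant conull Borel subset of $Y\times Z$ with an invariant conull Borel subset of $X_1\times X_2$. We denote this common space by $(X,\mu)$, and its projection to $Z$ by $\zeta$. The maps $\pi_i$ are extended in any Borel way to $Y\times Z$.

\begin{theorem}\label{T:fiber}
Assume that $\cS$ is of type II$_1$ and that $\cT$ is not inner amenable. Then the following holds for all $z$ in a non-null subset of $Z$. There exist an isomorphism $w=(w_1,w_2):\cS\to\cE_1\times\cE_2$ and homomorphisms $\psi_i:\cE_i\to\cR_i$ such that
$$\pi_i(\,\cdot\,,z)\sim\psi_i\circ w_i\quad\text{for }i=1,2.$$
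\end{theorem}

\begin{proof}
Let $F,\cP,\delta$ be given by Lemma \ref{L:gap} for $\cT$. We may assume $\delta<1$. Put $\varepsilon=\delta/200$. We realize $F$ as a symmetric set of Borel automorphisms of $Z$ with graphs in $\cT$. On any product space with last factor $Z$, we let $h\in F$ act on that factor only. Let $H_i$ be a countable group of Borel automorphisms of $X_i$ whose orbits are the $\cR_i$-classes.

We first find a subset of $Y$ over which $F$ acts by product maps that are determined by $z$.

\medskip
{\bf Claim 1.} There exist a finite partition $\cQ$ of $X_1\times X_2$ into rectangles, maps $g^h=(g^h_1,g^h_2):\cQ\to H_1\times H_2$ for $h\in F$, a map $P:\cQ\to\cP$, a Borel map $\ell:Z\to\cQ$, and a non-null set $U\subset Y$ with the following property. Let $\mu_U$ be the normalized restriction of $\mu_Y$ to $U$. Let $E$ be the set of $x=(y,z)\in X\cap(U\times Z)$ such that
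$$\cQ(x)=\ell(z),\qquad\cP(z)=P(\ell(z)),\qquad hx=g^h(\ell(z))\,x\ \text{ for all }h\in F.$$
Then $(\mu_U\times\nu)(E)\ge1-\varepsilon$.

\smallskip
{\it Proof.}
Choose Borel maps $\gamma^h:X\to H_1\times H_2$ with $hx=\gamma^h(x)x$. The map $x\mapsto\big((\gamma^h(x))_{h\in F},\cP(\zeta(x))\big)$ has countable range. So, on a set $E_0$ with $\mu(E_0)>1-\varepsilon/2$, it agrees with a map that is constant on the atoms of a finite partition $\cQ$ into rectangles. This defines $g^h$ and $P$.

The set $Y_0$ of those $y$ whose section in $E_0$ has measure at least $1-\varepsilon/2$ is non-null. The measurable maps $Z\to\cQ$ form a separable space for the metric $\nu\{\ell\ne\ell'\}$. Hence, for some $\ell$, the set
$$U=\big\{y\in Y_0:\nu\{z:\cQ(\pi(y,z))\ne\ell(z)\}\le\varepsilon/2\big\}$$
is non-null. \hfill$\square$

\medskip
Put $\rho=\mu_U\times\nu$ and $f(y,z)=(\pi_1(y,z),z)$. The joining $\rho\otimes_f\rho$ is carried by pairs with the same $Z$-coordinate. We regard it as a measure $\omega$ on $U\times U\times Z$, with coordinates $(\tilde y,y,z)$.

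Let $\mathcal J$ be the convex set of symmetric probability measures on $\cS|_U$ with marginals $\mu_U$. For $p=\int\delta_y\times p_y\,d\mu_U(y)$ in $\mathcal J$, define a probability measure $\PP_p$ on $\Omega=U^3\times Z$, with coordinates $(\tilde y,y,y',z)$, as follows. Sample $(\tilde y,y,z)$ from $\omega$, and then sample $y'$ from $p_y$.

The map $p\mapsto\PP_p$ is affine. Under $\PP_p$, the triple $(y,y',z)$ has law $p\times\nu$, and each of $(\tilde y,z)$, $(y,z)$, $(y',z)$ has law $\rho$. Define the \emph{corner} map $q:\Omega\to X_1\times X_2$ by
$$q(\tilde y,y,y',z)=\big(\pi_1(y',z),\pi_2(\tilde y,z)\big).$$
Almost surely $\pi_1(y',z)\sim\pi_1(y,z)=\pi_1(\tilde y,z)$, so that $q$ is equivalent to the point $(\tilde y,z)$ of $X$. Thus
\begin{equation}\label{corner}
q\in X\quad\text{and}\quad\zeta(q)\sim z\qquad\PP_p\text{-almost surely.}
\end{equation}

\medskip
{\bf Claim 2.} For every $p\in\mathcal J$ there is a Borel map $d:X\to Z$ such that $\PP_p(d(q)=z)\ge3/4$.

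\smallskip
{\it Proof.}
Fix $h\in F$, and put $a_h(u,z)=(g_1^h(\ell(z))u,hz)$ for $(u,z)\in X_1\times Z$. On $E\cap h^{-1}E$ we have $f\circ h=a_h\circ f$ and $f=a_{h^{-1}}\circ f\circ h$. This set has $\rho$-measure at least $1-2\varepsilon$, and $h$ preserves $\rho$. By Lemma \ref{L:joining}, $\|h_*\omega-\omega\|\le18\varepsilon$. Since $p_y$ does not depend on $z$, it follows that
$$\|h_*\PP_p-\PP_p\|\le18\varepsilon.$$

Let $\Omega_0$ be the event that $(\tilde y,z)\in E$ and $(y',z)\in E$. Both $\Omega_0$ and $h^{-1}\Omega_0$ have probability at least $1-2\varepsilon$. On $\Omega_0$ the two points lie in the rectangle $\ell(z)$, and therefore so does $q$. Consequently,
\begin{equation}\label{equiv}
q\circ h=g^h(\cQ(q))\,q\quad\text{and}\quad\cP(z)=P(\cQ(q))\qquad\text{on }\Omega_0.
\end{equation}
Using the first identity for $h$ and for $h^{-1}$, we can apply Lemma \ref{L:joining} to $q$ with $G=\Omega_0\cap h^{-1}\Omega_0$. We obtain that $h\times h$ moves $\PP_p\otimes_q\PP_p$ by at most $162\varepsilon\le\delta$.

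Let $\lambda$ be the joint law of the two $Z$-coordinates under $\PP_p\otimes_q\PP_p$. It has marginals $\nu$, it is carried by $\cT$ because of \eqref{corner}, and $\|(h\times h)_*\lambda-\lambda\|\le\delta$ for all $h\in F$. By the second identity in \eqref{equiv}, the two coordinates lie in different atoms of $\cP$ with probability at most $4\varepsilon$. Lemma \ref{L:gap} now gives $\lambda(\Delta)\ge3/4$.

Let $\kappa_x$ be the conditional law of $z$ given $q=x$. It is carried by the countable class of $\zeta(x)$. So we can choose, in a Borel way, an atom $d(x)$ of $\kappa_x$ of maximal mass. Then
$$\PP_p(d(q)=z)=\EE_p\Big[\max_{z'}\kappa_q(z')\Big]\ge\EE_p\Big[\sum_{z'}\kappa_q(z')^2\Big]=\lambda(\Delta)\ge3/4.$$
This proves the claim. \hfill$\square$

\medskip
For $z\in Z$, consider the $\sigma$-finite measure
$$\hat\mu_z=\sum_{z'\sim z}\mu_Y\times\delta_{z'}.$$
It is invariant and ergodic for $\cS\times\cT$. For almost every $z$ it is carried by $X$. It is then an invariant ergodic measure for the Borel relation $\cR_1\times\cR_2$ on $X_1\times X_2$, in general singular with respect to $\mu$.

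Let $\hat\mu=\int\hat\mu_z\times\delta_z\,d\nu(z)$, a measure on $X\times Z$. Mass transport for $\cT$ gives
$$\hat\mu(B)=\int_X\big|\{z\sim\zeta(x):(x,z)\in B\}\big|\,d\mu(x).$$
Hence $\hat\mu$ is $\sigma$-finite, and
\begin{equation}\label{graph}
\hat\mu(\operatorname{graph}d)\le1\quad\text{for every Borel map }d:X\to Z.
\end{equation}
Denote by $\sigma_p$ the law of $(q,z)$ under $\PP_p$, and put $C=1/\mu_Y(U)$.

\medskip
{\bf Claim 3.} For every $p\in\mathcal J$ there is a Borel function $D_p:X\times Z\to[0,C]$ such that $D_p\hat\mu\le\sigma_p$ and $\int D_p\,d\hat\mu\ge1/2$.

\smallskip
{\it Proof.}
Consider the random variables
$$u=\pi_1(y,z)=\pi_1(\tilde y,z),\qquad u'=\pi_1(y',z),\qquad v=\pi_2(\tilde y,z),$$
so that $q=(u',v)$. Let $k_z(u,\cdot)$ be a Borel version of the conditional law of $u'$ given $(u,z)$. After a change on a null set, it is a probability measure on the $\cR_1$-class of $u$ for \emph{every} $(u,z)\in X_1\times Z$.

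By the definition of $\omega$, the variable $\tilde y$ is independent of $(y,y')$ given $(u,z)$. So $k_z(u,\cdot)$ is also the conditional law of $u'$ given $(u,v,z)$. The conditional law of $(u,v)$ given $z$ is $\mu_U\times\delta_z$, which is at most $C\hat\mu_z$.

Let $A$ be the event $\{k_z(u,u')\le k_z(u',u)\}$. Since $p$ is symmetric, $(u,u',z)$ and $(u',u,z)$ have the same law. Thus $\PP_p(A)\ge1/2$. For every Borel function $\phi\ge0$,
\begin{align*}
\EE_p[1_A\,\phi(q,z)]
&\le C\iint\sum_{u'\sim u}k_z(u',u)\,\phi(u',v,z)\,d\hat\mu_z(u,v)\,d\nu(z)\\
&=C\iint\sum_{u\sim u'}k_z(u',u)\,\phi(u',v,z)\,d\hat\mu_z(u',v)\,d\nu(z)\\
&=C\int\phi\,d\hat\mu.
\end{align*}
The middle equality is mass transport for $\hat\mu_z$ and the subrelation $\cR_1\times\Delta$. So the image of $\PP_p|_A$ under $(q,z)$ has a density $D_p\le C$ with respect to $\hat\mu$. This density has the required properties. \hfill$\square$

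\medskip
Let $\rho_i^z$ be the image of $\mu_U$ under $\pi_i(\,\cdot\,,z)$, and put
$$\sigma_\infty=\int\rho_1^z\times\rho_2^z\times\delta_z\,d\nu(z).$$

\medskip
{\bf Claim 4.} There is a non-zero $D\in L^2(\hat\mu)$ with $D\ge0$ and $D\hat\mu\le\sigma_\infty$.

\smallskip
{\it Proof.}
Choose an ergodic $s\in[\cS|_U]$. Let $p_n\in\mathcal J$ be the average over $|j|\le n$ of the laws of $(y,s^jy)$, where $y$ has law $\mu_U$. Consider a box $B=B_1\times B_2\times B_3\subset X_1\times X_2\times Z$. Let $b(y,z)$ be the conditional probability under $\omega$, given $(y,z)$, that $\pi_2(\tilde y,z)\in B_2$. Then $\int b(y,z)\,d\mu_U(y)=\rho_2^z(B_2)$ for almost every $z$, and
$$\sigma_{p_n}(B)=\int_{B_3}\int b(y,z)\,1_{B_1}(\pi_1(y',z))\,dp_n(y,y')\,d\nu(z).$$
The mean ergodic theorem and dominated convergence give
\begin{equation}\label{box}
\sigma_{p_n}(B)\to\sigma_\infty(B).
\end{equation}

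We have $\|D_{p_n}\|_2^2\le C$. So a subsequence of $(D_{p_n})$ converges weakly in $L^2(\hat\mu)$ to some $D\ge0$. If $\hat\mu(K)<\infty$, then \eqref{box} gives $\int_{B\cap K}D\,d\hat\mu\le\sigma_\infty(B)$. Letting $K$ increase, we see that $D\hat\mu$ is a finite measure which is dominated by $\sigma_\infty$ on boxes. By the monotone class theorem, $D\hat\mu\le\sigma_\infty$.

It remains to show that $D\ne0$. Let $D'=\sum t_nD_{p_n}$ be a finite convex combination, and put $p=\sum t_np_n$. Then $D'\hat\mu\le\sigma_p$, and $D'\hat\mu$ has mass at least $1/2$. By Claim 2, the complement of the graph of some Borel map $d$ has $\sigma_p$-measure at most $1/4$. Using \eqref{graph} and the Cauchy--Schwarz inequality, we get
$$\|D'\|_2\ge\int_{\operatorname{graph}d}D'\,d\hat\mu\ge1/4.$$
By Mazur's lemma, $D$ is a norm limit of such combinations. Thus $\|D\|_2\ge1/4$. \hfill$\square$

\medskip
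We can now finish the proof. By Claim 4, $D(\,\cdot\,,z)\hat\mu_z\le\rho_1^z\times\rho_2^z$ for almost every $z$. So for all $z$ in a non-null set, the measures $\hat\mu_z$ and $\rho_1^z\times\rho_2^z$ are not mutually singular. Fix such a $z$, with $\hat\mu_z$ carried by $X$.

Let $\bar\rho_i=\sum_{g\in H_i}c_g\,g_*\rho_i^z$, where $c_g>0$ and $\sum c_g=1$. This measure is quasi-invariant for $\cR_i$. It is also ergodic, because $\pi_i(\,\cdot\,,z)$ pulls $\cR_i$-invariant sets back to $\cS$-invariant sets. Hence $\bar\rho_1\times\bar\rho_2$ is quasi-invariant and ergodic for $\cR_1\times\cR_2$. Two ergodic quasi-invariant measures are either singular or equivalent, so
$$\hat\mu_z=r\cdot(\bar\rho_1\times\bar\rho_2)\quad\text{for a Borel function }0<r<\infty.$$
Since $\hat\mu_z$ is invariant under $H_1\times\{e\}$, Fubini's theorem shows that $\lambda_1=r(\,\cdot\,,v)\bar\rho_1$ is $H_1$-invariant for $\bar\rho_2$-almost every $v$. Fix such a $v$. In the same way we obtain a $\sigma$-finite $\cR_2$-invariant measure $\lambda_2$ equivalent to $\bar\rho_2$.

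The map $\pi(\,\cdot\,,z)$ sends $\mu_Y$ to a measure dominated by $\hat\mu_z$, and $\hat\mu_z$ is equivalent to $\lambda_1\times\lambda_2$. It is therefore a stable isomorphism
$$\pi(\,\cdot\,,z):\cS\to(\cR_1,\lambda_1)\times(\cR_2,\lambda_2).$$
Choose ergodic pmp relations $\cE_i$ and stable isomorphisms $\psi_i:\cE_i\to(\cR_i,\lambda_i)$. At least one $\cE_i$ is of type II$_1$. After amplifying it, we may assume that $(\psi_1\times\psi_2)^{-1}\circ\pi(\,\cdot\,,z)$ has index $1$. This map is then equivalent to an isomorphism $w$, as required.
\end{proof}

The decomposition in Theorem \ref{T:fiber} depends a priori on $z$. The next proposition will remove this dependence. It is an analogue for equivalence relations of the countability theorem of Isono and Marrakchi \cite{IM19}, and like that theorem it rests on Popa's spectral gap argument \cite{Po08}. By a \emph{decomposition} of $\cS$ we mean an isomorphism $w=(w_1,w_2):\cS\to\cE_1\times\cE_2$.

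\begin{proposition}\label{P:countable}
Let $\cS$ be an ergodic relation on $(Y,\mu_Y)$ which is not inner amenable. Then there is a countable set $\mathcal D$ of decompositions of $\cS$ with the following property. For every decomposition $w$ there is $w'\in\mathcal D$ such that $w_i$ depends only on $w_i'$ for $i=1,2$.
\end{proposition}

\begin{proof}
Let $w:\cS\to\cE_1\times\cE_2$ be a decomposition, with $\cE_i$ defined on $W_i$. By Lemma \ref{L:product}, neither $\cE_i$ is inner amenable. Choose data $(F_i,\cP_i,\delta)$ for $\cE_i$ as in Lemma \ref{L:gap}, with a common rational $\delta$. Through $w$, we view $F_i$ as a finite tuple in $[\cS]$, and $\cP_i$ as a map from $Y$ to $\{1,\dots,|\cP_i|\}$.

Once $\delta$ and the four cardinalities are fixed, these data range in a separable metric space. So there is a countable set $\mathcal D$ such that, for every $w$, some $w':\cS\to\cE_1'\times\cE_2'$ in $\mathcal D$ satisfies the following for $i=1,2$:
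\begin{itemize}
\item each $h\in F_i$ is within $\delta/4$ of an element of $[\cE_i']\subset[\cS]$;
\item $\cP_i$ agrees with a function of $w_i'$ outside a set of measure $\delta/4$.
\end{itemize}
We show that $w_1$ depends only on $w_1'$. The other case is symmetric.

Let $t\in[\cE_2']\subset[\cS]$, and let $\lambda$ be the law of $(w_1(y),w_1(ty))$, a measure on $\cE_1$. Since $t$ commutes with $[\cE_1']$, we have $\mu_Y\{y:hty\ne thy\}\le\delta/2$ for $h\in F_1$. The measure $(h\times h)_*\lambda$ is the law of $(w_1(hy),w_1(hty))$, while $\lambda$ is the law of $(w_1(hy),w_1(thy))$. Hence $\|(h\times h)_*\lambda-\lambda\|\le\delta$. Since $t$ fixes $w_1'$, we also have $\mu_Y\{y:\cP_1(ty)\ne\cP_1(y)\}\le\delta/2$. Lemma \ref{L:gap} gives
\begin{equation}\label{uniform}
\mu_Y\{y:w_1(ty)=w_1(y)\}\ge3/4\quad\text{for all }t\in[\cE_2'].
\end{equation}

Identify $Y$ with $W_1'\times W_2'$ through $w'$. Apply \eqref{uniform} to the powers of an ergodic element of $[\cE_2']$, and use the mean ergodic theorem. For every finite partition of $W_1$, it follows that $w_1(a,b)$ and $w_1(a,b')$ lie in the same atom for a set of $(a,b,b')$ of measure at least $3/4$. Taking increasing partitions which separate points, we get $w_1(a,b)=w_1(a,b')$ on a set of measure at least $3/4$.

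The set where $w_1(a,b)\sim w_1(a,b')$ is thus non-null. It is invariant under the ergodic relation $\cE_1'\times\cE_2'\times\cE_2'$, so it is conull.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{A}]
By Lemma \ref{L:product}, no $\cS_j$ is inner amenable. So the statement is symmetric in the two decompositions. It is trivial if $m=1$ or $n=1$.

Suppose that $m=n=2$. If one of the four relations is finite, it is stably isomorphic to the relation on one point, and we are in the trivial case. Otherwise, after amplifying $\cS_1$, we may assume that $\theta=(\pi_1,\pi_2)$ is an isomorphism. Let $Y$ and $Z$ be the spaces of $\cS_1$ and $\cS_2$. Let $\mathcal D$ be given by Proposition \ref{P:countable} for $\cS_1$. For $w\in\mathcal D$, put
$$Z_w=\{z\in Z:\pi_i(\,\cdot\,,z)\text{ depends only on }w_i\text{ for }i=1,2\}.$$
This set is measurable by Fubini's theorem, and it is $\cS_2$-invariant up to a null set. By Theorem \ref{T:fiber} and Proposition \ref{P:countable}, the union of the countably many sets $Z_w$ is non-null. So one of them is conull.

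We have obtained a decomposition $(w_{11},w_{21}):\cS_1\to\cE_{11}\times\cE_{21}$ such that $\pi_i(\,\cdot\,,z)$ depends only on $w_{i1}$, for almost every $z$. Exchanging $\cS_1$ and $\cS_2$, we obtain a decomposition $(w_{12},w_{22}):\cS_2\to\cE_{12}\times\cE_{22}$ such that $\pi_i(y,\,\cdot\,)$ depends only on $w_{i2}$, for almost every $y$. Let $\beta_1,\beta_2$ be the inverses of these decompositions.

Replace first $w_{21}$ and then $w_{22}$ by an independent copy. Almost surely, neither step changes the $\cR_1$-class of $\pi_1$. Hence $\pi_1\sim\alpha_1(w_{11},w_{12})$ for some Borel map $\alpha_1$. Similarly, $\pi_2\sim\alpha_2(w_{21},w_{22})$. Thus $\theta\circ(\beta_1\times\beta_2)\sim\alpha_1\times\alpha_2$, and it follows that $\alpha_1$ and $\alpha_2$ are stable isomorphisms.

The general case follows by induction on $m+n$. By symmetry, assume $n\ge3$. Apply the case $(m,n-1)$, treating $\cS_{n-1}\times\cS_n$ as one factor. This gives, in particular, a stable isomorphism $\cE_1'\times\dots\times\cE_m'\to\cS_{n-1}\times\cS_n$. Apply the case $(m,2)$ to its inverse, and substitute the resulting products $\cE_{i,n-1}\times\cE_{in}$ for the $\cE_i'$.
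\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
Apply Theorem \ref{A} to any stable isomorphism $\theta:\cS_1\times\dots\times\cS_n\to\cR$. Primeness is invariant under stable isomorphism. So for each $i$ exactly one $\cE_{ij}$ is of type II$_1$, and the others may be taken trivial. Let $I_j$ be the set of $i$ for which $\cE_{ij}$ is of type II$_1$. Then $\theta\sim\theta_1\times\dots\times\theta_n$, where
$$\theta_j=\Big(\prod_{i\in I_j}\alpha_i\Big)\circ\beta_j^{-1}:\cS_j\to\cR_{I_j}.$$
Taking $t_j$ to be the index of $\theta_j$ proves (1). If $\cS_j$ is prime, then $I_j$ is a singleton, which proves (2).

In particular, every stable isomorphism $\cR\to\cR$ is equivalent to a product of stable isomorphisms $\cR_j\to\cR_{\tau(j)}$, for some permutation $\tau$. Composing them along the cycle of $\tau$ through $j$ shows that the product of their indices along that cycle belongs to $\mathcal F(\cR_j)$. This gives one inclusion in (3), and the other is clear.
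\end{proof}

The proof of Theorem \ref{C} starts from the fact that nearby cocycles of a relation with property (T) are cohomologous. This local rigidity principle is also the starting point of Ioana's superrigidity theorem for profinite actions \cite{Io11}.

\begin{proof}[Proof of Theorem \ref{C}]
After amplifying $\cS_1$, we may assume that $\cR(\Gamma\car X)=\cS_1\times\cS_2$ on $X=Y\times Z$, and that $\theta$ is the identity. Discard a null set so that the action is free. Define a cocycle $c$ by $x'=c(x',x)x$.

Let $L$ be the Polish group of measurable maps $Z\to\Gamma$, with the metric $\nu\{b\ne b'\}$. It acts on cocycles $d:\cS_2\to\Gamma$, taken modulo null sets, by
$$(b\cdot d)(z',z)=b(z')\,d(z',z)\,b(z)^{-1}.$$
Put $c_y(z',z)=c((y,z'),(y,z))$. For $y'\sim y$, define $c_{y',y}\in L$ by $c_{y',y}(z)=c((y',z),(y,z))$. The cocycle identity gives
\begin{equation}\label{coc}
c_{y'}=c_{y',y}\cdot c_y.
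\end{equation}

\medskip
{\bf Claim.} There exist a cocycle $d:\cS_2\to\Gamma$ with countable stabilizer $\Lambda<L$, and a Borel map $y\mapsto b_y\in L$, such that $b_y\cdot c_y=d$ for almost every $y$.

\smallskip
{\it Proof.}
Let $F,\delta$ be given by Lemma \ref{L:T} for $\cS_2$. By separability of $L^F$, we can choose $d$ among the cocycles $c_y$ so that the following holds for a non-null set of $y$: outside a set of $z$ of measure $\delta$, we have $c_y(hz,z)=d(hz,z)$ for all $h\in F$.

For such $y$, apply Lemma \ref{L:T} to the subrelation $\{c_y=d\}$. We get $c_y=d$ on $\cS_2|_V$ for some non-null $V$. Choose a Borel map $j:Z\to V$ with $j(z)\sim z$ almost everywhere. Then $b(z)=d(z,j(z))\,c_y(j(z),z)$ satisfies $b\cdot c_y=d$.

If $b\in\Lambda$, then $\{z:b(z)=e\}$ is $\cS_2$-invariant. So distinct elements of $\Lambda$ are at distance $1$, and $\Lambda$ is countable. The Borel set $\{(y,b):b\cdot c_y=d\}$ therefore has countable sections. By the Lusin--Novikov theorem, its projection to $Y$ is Borel and admits a Borel section. This projection is non-null, and it is invariant by \eqref{coc}. Hence it is conull. \hfill$\square$

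\medskip
By \eqref{coc}, the formula $a(y',y)=b_{y'}c_{y',y}b_y^{-1}$ defines a cocycle $a:\cS_1\to\Lambda$. For a sufficiently large finitely generated subgroup $\Lambda_0<\Lambda$, the subrelation $a^{-1}(\Lambda_0)$ satisfies the hypothesis of Lemma \ref{L:T} for $\cS_1$. So $a(\cS_1|_U)\subset\Lambda_0$ for some non-null $U\subset Y$.

Choose a non-null set $V\subset Z$ on which the generators of $\Lambda_0$, and hence all its elements, are constant. Let $\Sigma_1<\Gamma$ be the group of these constant values, and regard $a$ on $\cS_1|_U$ as $\Sigma_1$-valued. Let $\Sigma_2$ be the centralizer of $\Sigma_1$ in $\Gamma$. Since $\Lambda_0$ stabilizes $d$, the cocycle $d$ is almost everywhere $\Sigma_2$-valued on $\cS_2|_V$.

Put $\psi(y,z)=b_y(z)\cdot(y,z)$, using a jointly Borel version of $b_y(z)$. Then $\psi\sim\mathrm{id}$. There is a conull Borel set $B\subset U\times V$ such that
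\begin{equation}\label{split}
\psi(y',z')=a(y',y)\,d(z',z)\,\psi(y,z)
\end{equation}
for all equivalent points $(y,z),(y',z')\in B$.

Let $\Gamma_0=\Sigma_1\Sigma_2$ and $X_0=\Gamma_0\psi(B)$. This is a non-null Borel set. If $\gamma X_0$ meets $X_0$, then \eqref{split} and freeness give $\gamma\in\Gamma_0$. So $\Gamma_0$ has finite index and, by ergodicity, $\Gamma\car X$ is induced from $\Gamma_0\car X_0$.

On some non-null set $B'\subset B$ the function $b_y(z)$ is constant, so $\psi$ is injective there. The restrictions to $B'$ of $\cS_1\times\Delta$ and $\Delta\times\cS_2$ have infinite classes almost everywhere. By \eqref{split}, both $\Sigma_1$ and $\Sigma_2$ are infinite.

Now assume that $\Gamma$ is icc. The group $\Sigma_1\cap\Sigma_2$ is central in $\Gamma_0$, and hence trivial. Fix $y_0\in U$ and $z_0\in V$ whose sections in $B$ are conull in $V$ and $U$, respectively. For $\sigma_i\in\Sigma_i$ and $(y,z)\in B$ with $(y,z_0),(y_0,z)\in B$, set
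$$r\big(\sigma_1\sigma_2\psi(y,z)\big)=\big(\sigma_1\psi(y,z_0),\,\sigma_2\psi(y_0,z)\big)\in X\times X.$$
Compare two choices $(\sigma_1,\sigma_2,y,z)$ and $(\sigma_1',\sigma_2',y',z')$. By \eqref{split} and freeness, equality of the arguments of $r$ and equality of the values are each equivalent to
$$y\sim y',\qquad z\sim z',\qquad\sigma_1=\sigma_1'a(y',y),\qquad\sigma_2=\sigma_2'd(z',z).$$
So $r$ is a well defined Borel injection on a conull subset of $X_0$. It is equivariant for the product action of $\Sigma_1\times\Sigma_2$ on $X\times X$.

Let $\eta$ be the image under $r$ of the normalized measure on $X_0$, with marginals $\eta_1,\eta_2$. It is invariant and ergodic. The group $\Sigma_1$ acts ergodically on $(X,\eta_1)$ and fixes the second coordinate, so $\eta=\eta_1\times\eta_2$. Thus $r$ identifies $\Gamma_0\car X_0$ with the product of the actions $\Sigma_i\car X_i=(X,\eta_i)$.

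Finally, $r\circ\psi$ is a product map on $U\times V$. Composing it with class preserving Borel maps $Y\to U$ and $Z\to V$, we see that $\theta$ is equivalent to a product map $\theta_1\times\theta_2$. As noted in Section \ref{S:term}, $\theta_1$ and $\theta_2$ are then stable isomorphisms.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
Suppose that $\cR(\Gamma\car X)$ is not prime, and let $\Sigma_1,\Sigma_2$ be given by Theorem \ref{C}. Their projections to $\Gamma_i$ commute and generate a finite index subgroup. As $\Gamma_i$ is icc, they intersect trivially. One of them is therefore finite. Being normalized by a finite index subgroup of $\Gamma_i$, it is trivial.

Thus there is a partition $T_1\sqcup T_2=\{1,\dots,n\}$ into non-empty sets such that $\Sigma_j$ is a finite index subgroup of $\Gamma_{T_j}$. An action induced from a product action of $\Sigma_1\times\Sigma_2$ is the product of the induced actions of $\Gamma_{T_1}$ and $\Gamma_{T_2}$. So $\Gamma\car X$ splits along $T_1\sqcup T_2$. Iterating, we obtain a partition $S_1\sqcup\dots\sqcup S_k$ with prime factors. Icc groups with property (T) are not inner amenable, so Corollary \ref{B} applies to these factors.

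For uniqueness we argue as in \cite{Dr19a}. Suppose that $\Gamma\car X$ is a product action $\Gamma_T\times\Gamma_{T^c}\car Y_1\times Y_2$. Then
$$L^\infty(X_j)=L^\infty(X)^{\Gamma_{S_j^c}}=L^\infty(Y_1)^{\Gamma_{T\setminus S_j}}\,\bar\otimes\,L^\infty(Y_2)^{\Gamma_{T^c\setminus S_j}}.$$
So $\Gamma_{S_j}\car X_j$ splits along $(S_j\cap T)\sqcup(S_j\setminus T)$. By primeness, $S_j\subset T$ or $S_j\subset T^c$. Hence any two partitions with prime factors refine each other.

Finally, if every $\Gamma_i$ acts ergodically, then the action has no non-trivial splitting of this kind, and $k=1$.
\end{proof}

\end{document}
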